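# Huppert's conjecture up to isogeny, and recognition of simple groups by order and character degrees

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

All groups are finite, and $\mathrm{cd}(G)$ is the set of irreducible character degrees of $G$, without multiplicities.

**Previous results.** Tong-Viet [TV] proved that every nonabelian simple group is determined by its degrees *with multiplicities*. Bessenrodt, Nguyen, Olsson and Tong-Viet [BNOT] extended this to quasisimple groups. Bian and Yang [BY] showed that it fails for almost simple groups.

Huppert [Hu] conjectured that if $S$ is nonabelian simple and $\mathrm{cd}(G)=\mathrm{cd}(S)$, then $G\cong S\times A$ with $A$ abelian. This is known for alternating groups [BTZ], for sporadic and exceptional groups (see [TV2]), and for some classical groups of small rank. The latter include $L_2(q)$, $L_3(q)$, $U_3(q)$ and $PSp_4(q)$, by work of Huppert and Wakefield (see [TV, §4]). Classical groups of large rank have remained open [TV2, Va].

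Wang and Zheng [WZ] recently disproved the conjecture: the subgroup of index $2$ in $PGL_4(5)$ has the same degree set as $L_4(5)$. Vasil'ev [Va, Problem 2.4] asks whether the order and the degree set together determine every simple group.

**New results.** We first remove the multiplicities from Tong-Viet's theorem, keeping only the order, which they determine. This answers Vasil'ev's question.

**Theorem A.** *Let $S$ be any nonabelian simple group. If $|G|=|S|$ and $\mathrm{cd}(G)=\mathrm{cd}(S)$, then $G\cong S$.*

For all but finitely many $S$ we also remove the order. Write $\mathrm{Inndiag}(S)$ for the group of inner-diagonal automorphisms, taken to be $S$ if $S$ is not of Lie type.

**Theorem B.** *For all but finitely many nonabelian simple groups $S$ the following holds. If $\mathrm{cd}(G)=\mathrm{cd}(S)$, then $G'$ is quasisimple, $G'/Z(G')\cong S$, and*
$$S\le G/Z(G)\le \mathrm{Inndiag}(S).$$

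The example of Wang and Zheng has exactly this shape.

**Corollary C.** *Huppert's conjecture holds for all but finitely many of the following simple groups:*

* *$PSp_{2n}(q)$, for any $q$;*
* *$\Omega^\pm_{2n}(q)$ with $q$ even;*
* *$L_n(q)$ with $(n,q-1)=1$, and $U_n(q)$ with $(n,q+1)=1$.*

Here $n$ and $q$ both vary. To my knowledge these are the first families of unbounded Lie rank for which the conjecture is proved. The finite sets excluded in Theorem B and Corollary C are not made explicit.

The outline follows Huppert's method, and the use of the Steinberg degree comes from [TV]. Composition factors are identified by Artin's invariants, as in [KLST]. The main new step is Proposition 6.1. It replaces the usual analysis of maximal subgroups by a class count in the spirit of the non-coprime $k(GV)$ problem [GT].

## 2. Notation and quoted results

By the known cases of Huppert's conjecture, we may assume throughout that $S$ is one of
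$$L_n^\epsilon(q)\ (n\ge4),\qquad PSp_{2n}(q),\ \Omega_{2n+1}(q)\ (n\ge3),\qquad P\Omega^\pm_{2n}(q)\ (n\ge4),$$
other than $L_4(2)\cong A_8$ and $U_4(2)\cong PSp_4(3)$. Here $L^+=L$, $L^-=U$ and $q=p^f$. Let $\ell\ge3$ be the rank of the algebraic group, and put $P=|S|_p$. Then $P\le q^{\ell^2}$ and $|S|<P^3$.

**Throughout, $G$ is a group with $\mathrm{cd}(G)=\mathrm{cd}(S)$.**

Write $b(X)$ for the largest degree of a group $X$, and $d(X)$ for its smallest degree greater than $1$. For $T$ simple, $d_0(T)$ is the least degree of a nontrivial irreducible complex projective representation. We count the Tits group as sporadic.

**(F1)** The only degree of $S$ divisible by $P$ is $P$. The only $p$-power degrees are $1$ and $P$ [TV, Lemma 2.7].

**(F2)** Every nonabelian simple group $T$ has a nontrivial irreducible character that is *extendible*, meaning that it extends to $\mathrm{Aut}(T)$ [TV, Lemma 2.9]. In Lie type, the following are extendible [Ma2, Theorems 2.4, 2.5]:

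* the Steinberg character;
* all unipotent characters in types $A$, ${}^2A$, ${}^2D$, ${}^2E_6$;
* in odd characteristic $t$, a nontrivial unipotent character of least degree.

The last has degree less than $|T|_t-1$ unless $T$ has type $A_1$. Unipotent degrees are taken from [Ca, §§13.8, 13.9].

**(F3)** If $T^k$ is a nonabelian chief factor of $G$ and $1\ne\tau\in\mathrm{Irr}(T)$ is extendible, then $\tau\times\dots\times\tau$ extends to $G$ [TV, Lemma 2.10]. Also $\tau\times1\times\dots\times1$ extends to its inertia group, which has index $k$. Hence
$$\tau(1)^k,\ k\tau(1)\in\mathrm{cd}(S).$$

**(F4)** By [MZ, Theorem 1.1], a prime-power degree $w\ne1,P$ of $S$ is one of the following:

1. $(q^n-\epsilon)/(q-\epsilon)$, where $S=L_n^\epsilon(q)$, $n\ge5$ is prime, and $q>2$ if $\epsilon=+$;
2. $(q^n\pm1)/2$, where $S=PSp_{2n}(q)$ and $q$ is odd;
3. $7$ or $27$, where $S=Sp_6(2)$.

In the first two cases $w$ is odd and $11\le w\le d(S)+1$.

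**(F5)** Minimal degrees are taken from [TZ, Lü, At]. In particular $d(S)\ge(q^\ell-1)/2$. For $q$ odd and $n\ge 3$, the nontrivial irreducible characters of $Sp_{2n}(q)$ of degree at most $(q^n+1)/2$ are the Weil characters. There are two of each degree $(q^n\pm1)/2$. The outer diagonal automorphism interchanges the members of each pair, and exactly one pair is trivial on the centre.

A *primitive prime divisor* of $p^e-1$ is a prime modulo which $p$ has order $e$. By Zsigmondy's theorem, one exists if $e\ge3$ and $(p,e)\ne(2,6)$. It is then at least $\max(5,e+1)$.

## 3. Nonabelian chief factors

This section applies to every $S$ in our list. If $T^k$ is a nonabelian chief factor of $G$, every degree of $T^k$ divides a degree of $S$. Hence $\pi(T)\subseteq\pi(S)$ by the Itô–Michler theorem.

**Lemma 3.1.** *If $K/M\cong T^k$ is a nonabelian chief factor of $G$, then $d_0(T)\le|T|_p$.*

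*Proof.* Take $\chi\in\mathrm{Irr}(G)$ of degree $P$, $\varphi\in\mathrm{Irr}(K)$ below $\chi$, and $\theta\in\mathrm{Irr}(M)$ below $\varphi$.

Suppose $\varphi_M=\theta$. By (F3) there is a nonlinear $\rho\in\mathrm{Irr}(G/M)$ that is irreducible on $K$. By Gallagher's theorem, $\varphi\rho_K$ is irreducible and $\varphi$ is the only extension of $\theta$ to $K$. So $\theta$, $\varphi$ and $\varphi\rho_K$ have the same inertia group in $G$. By [Is, Theorem 6.16] and the Clifford correspondence, $\chi\rho$ is irreducible. This contradicts (F1).

Thus $\varphi_M$ is reducible. So $T^k$ has a proper subgroup of $p$-power index, or an irreducible projective representation of $p$-power degree greater than $1$. The same then holds for $T$, and either alternative gives the result. ∎

**Lemma 3.2.** *If $T^k$ is a nonabelian chief factor of $G$, then $T$ is not of Lie type in a characteristic $t\ne p$.*

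*Proof.* Otherwise put $Q=|T|_t\ge4$. Then $w=Q^k$ appears in (F4).

If $S=Sp_6(2)$, then $k=1$. Since $13\nmid|S|$, the group $T$ is $L_2(7)$ or $U_3(3)$. Both have an extendible character of degree $6<d(S)$, a contradiction.

In the other cases $k=1$, since otherwise $kQ<Q^k-1\le d(S)$, contrary to (F3). Thus $Q=w$ is odd and $Q-1\le d(S)$. Now (F2) and (F3) force $T=L_2(Q)$.

In case 1 of (F4) we have $|T|_p\le\max(q,4)$, and in case 2 we have $|T|_p\le3$. In both cases $|T|_p<(Q-1)/2=d_0(T)$, contradicting Lemma 3.1. ∎

**Proposition 3.3.** *Suppose that $L=G'$ is perfect and that $L/Z(L)\cong T^k$ is a chief factor of $G$, with $T$ of Lie type in characteristic $p$. Then $k=1$ and $T\cong S$.*

*Proof.* Write $|T|_p=p^{N(T)}$. By (F1) and (F3), $N(S)=kN(T)$. Restricting a character of degree $d(S)$ to $L$ gives
$$d_0(T)\le d(S).\tag{1}$$

Let $Y=C_G(L)$. Then $Y'\le Z(L)\le Z(Y)$, so $Y$ is nilpotent. The group $G/LY$ is an abelian subgroup of $\mathrm{Out}(T)\wr S_k$ that is transitive on the factors. Its order therefore divides $k|\mathrm{Out}(T)|$.

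For a prime not dividing $k|T||\mathrm{Out}(T)|$, the Sylow subgroup of $G$ is thus normal and abelian, and the prime divides no degree. Every prime dividing $|\mathrm{Out}(T)|$ divides $6N(T)|T|$. Hence
$$\pi(T)\subseteq\pi(S)\subseteq\pi(T)\cup\pi(6N(S)).\tag{2}$$

*Artin invariants.* In the order formula for a group $T$ over $\mathbb F_{p^g}$, regard $p$ as an indeterminate. Let $I(T)$ be the set of $e$ for which the cyclotomic polynomial $\Phi_e(p)$ occurs. For $e\ge3$, a primitive prime divisor of $p^e-1$ divides $|T|$ exactly when $e\in I(T)$. Let $\omega>\omega_2$ be the two largest elements of $I(T)$, and put
$$\mu=\omega/(\omega-\omega_2),\qquad \kappa=2N/\omega.$$
The groups with $\omega_2>\omega/2$ are listed below. Here $U_4=P\Omega_6^-$, and $m$ is the largest odd integer not exceeding $n$.

| group | $\omega/g$ | $\omega_2/g$ | $\mu$ | $\kappa$ |
|---|---|---|---|---|
| $L_n$, $n\ge3$ | $n$ | $n-1$ | $n$ | $n-1$ |
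| $P\Omega^-_{2n}$, $n\ge3$ | $2n$ | $2n-2$ | $n$ | $n-1$ |
| $PSp_{2n},\Omega_{2n+1}$, $n\ge3$ | $2n$ | $2n-2$ | $n$ | $n$ |
| $P\Omega^+_{2n}$, $n\ge4$ | $2n-2$ | $2n-4$ | $n-1$ | $n$ |
| $U_n$, $n\ge5$ | $2m$ | $2m-4$ | $m/2$ | $\lfloor n/2\rfloor$ |
| $F_4$ | 12 | 8 | 3 | 4 |
| ${}^2E_6$ | 18 | 12 | 3 | 4 |
| $E_6$ | 12 | 9 | 4 | 6 |
| $E_7$ | 18 | 14 | 9/2 | 7 |
| $E_8$ | 30 | 24 | 5 | 8 |

We claim that $S$ and $T$ have the same $\omega$ and $\omega_2$.

Suppose first that $p>2$ or $\omega_2(S)>6$. Then primitive prime divisors exist for all $e\ge\omega_2(S)$. For $e\in\{\omega(S),\omega_2(S)\}$ they exceed $3$, $f$ and $n$, and so do not divide $6N(S)$. The only possible exception is $S=L_n(p)$ with $n$ prime and $e=n-1$. Outside that case, (2) gives the claim. In that case (2) still gives $\omega(T)=n$, which forces $T=L_n(p)$.

The remaining groups $S$ are
$$L_5(2),\ L_6(2),\ L_7(2),\ L_4(4),\ U_5(2),\ U_6(2),\ Sp_6(2),\ Sp_8(2),\ \Omega_8^\pm(2),\ \Omega_{10}^+(2).$$
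In each, the largest prime divisor $r$ of $|S|$ divides $|S|$ exactly once and does not divide $6N(S)$. So $r$ divides $|T|$, and $T^k$ has a degree divisible by $r^k$. Hence $k=1$ and $N(T)=N(S)$. By (2), $\max(\omega,6)$ is also the same for $S$ and $T$. These two invariants give $T\cong S$ or $\{S,T\}=\{L_4(4),\Omega_8^-(2)\}$. This proves the claim.

Now $\mu(S)=\mu(T)$ and $\kappa(S)=k\kappa(T)$. Note that $\kappa(S)\le\mu+1$ and $\kappa(T)\ge\mu-1$. Unless $k=1$ and $T\cong S$, the table leaves five cases.

(a) *$k=1$ and $\{S,T\}=\{L_n(s^2),P\Omega^-_{2n}(s)\}$, with $(n,s)\neq(3,2)$.* The orthogonal group has an extendible character of degree
$$\frac{(s^n+1)(s^{n-1}-s)}{s^2-1}<\frac{s^{2n}-s^2}{s^2-1}=d_0(L_n(s^2)).$$
This contradicts (F3) if $S$ is the linear group, and (1) otherwise.

(b) *$k=1$ and $\{S,T\}=\{PSp_{2n}(q),\Omega_{2n+1}(q)\}$, with $q$ odd.* If $S$ is symplectic, then $d(S)\le(q^n+1)/2<d_0(T)$, contradicting (1). If $T$ is symplectic, a Weil character of $T$ has cyclic stabilizer of index $2$ in $\mathrm{Out}(T)$. So $G$ has a nonlinear degree at most $q^n+1$, which is less than $d(S)$.

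In the other cases $S=P\Omega_8^+(q)$. Here $d(S)=q(q^2+1)^2$ for $q\ge4$, and $d(S)=260$ for $q=3$. For $q=2$ the degrees begin $1,28,35,50$.

(c) *$k=2$ and $T=L_3(q^2)$ or $U_4(q)$.* By (F3), $2q^2(q^2+1)$ or $2q(q^2-q+1)$ is a degree of $S$. Neither is.

(d) *$k=1$ and $T={}^2E_6(s)$, with $s^3=q$.* The unipotent degree $s(s^4+1)(s^6-s^3+1)$ is less than $d(S)$, contradicting (F3).

(e) *$k=1$ and $T=F_4(s)$, with $s^2=q$.* Here $d(T)=s^8+s^4+1$ for $s$ odd, and $d(T)=s(s^3-1)^2(s^4+1)/2$ for $s$ even. The character of this degree is unique and $\mathrm{Out}(T)$ is cyclic, so it is extendible. If $s$ is odd or $s=2$, then $d(T)<d(S)$, contradicting (F3). Otherwise $d_0(T)=d(T)>d(S)$, contradicting (1). ∎

## 4. Proof of Theorem A

Assume $|G|=|S|$. The Fitting subgroup of $G$ is trivial by [TV, Lemma 2.8]. Let $K\cong T^k$ be a minimal normal subgroup, so that $T$ is nonabelian simple.

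A character of degree $P=|G|_p$ lies over a character of $K$ of degree $|K|_p$. Thus $|T|_p\in\mathrm{cd}(T)$, and $|T|_p>1$ by Lemma 3.1. Suppose $T$ is not of Lie type. By [MZ, Theorem 1.1], one of the following holds.

* **$T=A_{p+1}$ with $p\ge11$; or $T=M_{11},M_{12}$ with $p=11$; or $T=M_{24},Co_2,Co_3$ with $p=23$.** Each has a nontrivial extendible character of degree at most $5p$ (use degree $45$ for $M_{12}$). Since $k\le f\ell^2$, (F3) gives $5pf\ell^2\ge(p^{f\ell}-1)/2$. This is false for $p\ge11$ and $\ell\ge3$.

* **$(T,p)=(M_{11},2)$ or $({}^2F_4(2)',3)$.** The characters of degree $|T|_p$ are extendible [At], so $|T|_p^k=P$. As $|T|>|T|_p^3$, we get $|K|>P^3>|G|$, which is absurd.

* **$(T,p)=({}^2F_4(2)',2)$.** Then $27^k$ appears in (F4). In case 1 of (F4), Zsigmondy's theorem shows that $w$ is not a power of $3$. So $S=Sp_6(2)$, which is impossible because $13$ divides $|T|$.

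Hence $T$ is of Lie type, in characteristic $p$ by Lemma 3.2. By (F1) and (F3), $G$ has a character of degree $P$ that is irreducible on $K$. Gallagher's theorem and (F1) show that $G/K$ is abelian, so $G'=K$. Proposition 3.3 gives $K\cong S$, and comparing orders gives $G=K$. ∎

## 5. Large degrees of $S$

From now on $|S|$ is sufficiently large. The letters $c,C$ denote positive absolute constants, which may change from line to line. By [LMT],
$$b(S)\le\beta P,\qquad \beta=C(1+\log\ell)^3.\tag{3}$$
For fixed $\ell$ and $q\to\infty$, we have $b(S)=(1+o(1))P$ by [Se].

Write $S=H/Z(H)$ with $H$ of simply connected type, and put $z=|Z(H)|$. As $S$ is large, $H$ is its universal cover. Let $H^*$ be the dual group and $S^*=[H^*,H^*]$, which has index $z$. We use Lusztig's Jordan decomposition in the following form [GM, Chapter 2].

* Every degree in the series $\mathcal E(H,s)$ is divisible by $|H^*:C_{H^*}(s)|_{p'}$.
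* Every such degree equals $|H^*:C^\circ|_{p'}\psi(1)$ divided by a divisor of $z$. Here $C^\circ$ is the group of rational points of the connected centralizer of $s$, and $\psi$ is a unipotent character of $C^\circ$.
* The central character of $\mathcal E(H,s)$ is given by the image of $s$ in $H^*/S^*\cong\mathrm{Irr}(Z(H))$.

Let $r_e$ be the largest primitive prime divisor of $p^{ef}-1$. Let $\mathcal R$ be the set of $r_e$ for the indices $e$ below. Here $n_0$ is the odd member of $\{n,n-1\}$. Also $j^*=2j$, $j/2$ or $j$ according as $j$ is odd, $j\equiv2\pmod 4$ or $4\mid j$.

| $S$ | indices $e$ |
|---|---|
| $L_n$ | $n,\ n-1$ |
| $U_n$ | $n^*,\ (n-1)^*$ |
| $PSp_{2n},\Omega_{2n+1}$ | $2n,\ 2n-2,\ n_0$ |
| $P\Omega^-_{2n}$ | $2n,\ 2n-2$ |
| $P\Omega^+_{2n}$ | $2n-2,\ n_0$ |

For $r\in\mathcal R$ we have
$$r/\beta\to\infty\quad\text{as }|S|\to\infty.\tag{4}$$
Indeed $r>\ell f/2$. If $\ell$ and $f$ are bounded, the largest prime factor of $\Phi_{ef}(p)$ tends to infinity with $p$, by Siegel's theorem [Si].

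Each $r\in\mathcal R$ is prime to $z$, and the Sylow $r$-subgroups of $H^*$ are cyclic. The eigenvalues of an element $x_r\in S^*$ of order $r$ show that its centralizer in $H^*$ is a maximal torus $T_r$, with one exception. In types $B_n$ and $C_n$ with $e\in\{2n-2,n-1\}$, the centralizer has type $A_1$ and order $(q^{n-1}\pm1)q(q^2-1)$. Call $r$ *toral* outside this exception.

Define
$$D_r=|H^*:C_{H^*}(x_r)|_{p'}\,|C_{H^*}(x_r)|_p.$$
This is the degree of the character of $S$ corresponding to the Steinberg character of the centralizer. The order formulas give
$$r\nmid D_r,\qquad (D_r)_p\le q,\qquad D_r\ge cP.$$
By (3) and (4),
$$rD_r\text{ divides no degree of }S.\tag{5}$$

**Lemma 5.1.** *Every degree $h>1$ of $S$ that is prime to $p$ is divisible by some $r\in\mathcal R$.*

*Proof.* Suppose not, and let $h$ occur in $\mathcal E(H,s)$ with $s\in S^*$. Then $s$ centralizes an element of order $r$ for each $r\in\mathcal R$. So the order of $s$ divides each $|C_{S^*}(x_r)|=|C_{H^*}(x_r)|/z$. The orders $|C_{H^*}(x_r)|$ include the following pairs.

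| type | first order | second order |
|---|---|---|
| $L_n^\epsilon$ | $(q^n-\epsilon^n)/(q-\epsilon)$ | $q^{n-1}-\epsilon^{n-1}$ |
| $B_n,C_n$, $n$ odd | $q^n+1$ | $q^n-1$ |
| $B_n,C_n$, $n$ even | $q^n+1$ | $(q^{n-1}+1)q(q^2-1)$ |
| ${}^2D_n$ | $q^n+1$ | $(q^{n-1}+1)(q-1)$ |
| $D_n$, $n$ odd | $(q^{n-1}+1)(q+1)$ | $q^n-1$ |
| $D_n$, $n$ even | $(q^{n-1}+1)(q+1)$ | $(q^{n-1}-1)(q-1)$ |

Each pair has greatest common divisor $z$, so $s=1$.

By [Ma1, Theorem 6.8], a nontrivial unipotent degree of $S$ is prime to $p$ only if $S=Sp_{2n}(2)$. It is then one of
$$(2^n\pm1)(2^{n-1}\mp1),\qquad (2^n\pm1)(2^{n-1}\pm1)/3.$$
Each is divisible by a member of $\mathcal R$, a contradiction. ∎

Call a degree of $S$ *maximal* if no proper multiple of it is a degree of $S$.

**Lemma 5.2.** *If $r$ is toral, then $D_r$ is maximal.*

*Proof.* For bounded $\ell$, both $D_r$ and $b(S)$ are $(1+o(1))P$. So we may assume that $n$ is large.

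Let $D$ be a degree in $\mathcal E(H,s)$, with $s\in S^*$, that is divisible by $D_r$. By (5), $r\nmid D$, so we may take $s\in T_r$. With $C^\circ$ and $\psi$ as above, put $E=|C^\circ|_{p'}/\psi(1)_{p'}$. Then $r\mid E$ and
$$E\le |H|_{p'}/D_{p'}\le|T_r|\le Cq^n.\tag{6}$$

Up to isogeny, $C^\circ$ is a product of groups $GL_m^\pm(q^j)$ and at most two symplectic or orthogonal groups over $\mathbb F_q$. In types $A$ and ${}^2A$ one also factors out the scalars. The character $\psi$ is labelled by partitions and symbols.

By the hook formulas ([Ca, §13.8], [Ol]), $E$ is a power of $2$ times a product of factors $q^{jh}\pm1$, divided by $q-\epsilon$ in types $A$ and ${}^2A$. There is one factor for each hook or cohook, where $h$ is its length and $j=1$ for symbols. Some factor is divisible by $r$, and for this factor $jh\in\{n-1,n\}$.

Suppose $h\ge2$. View a partition as a $\beta$-set and a symbol as a pair of $\beta$-sets. The hook or cohook joins an entry $x$ of a row to a gap $x-h$ in the same or the other row. Put $y=x-\lfloor h/2\rfloor$.

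* If $y$ is absent from the row of $x$, then $(x,y)$ is another hook.
* If $y$ is present in that row, then $(y,x-h)$ is another hook or cohook.

Either way there is a second one of length at least $h/3$. Hence
$$E\ge(q^{n-1}-1)(q^{(n-1)/3}-1)/(q+1),$$
contradicting (6) for large $n$.

So $h=1$, and $C^\circ$ has a factor $GL_1^\pm(q^j)$ with $j\ge n-1$. In types $B_n$ and $C_n$ we have $j=n$, because $r$ is toral. In the other types, any remaining factor is $GL_1^\pm(q)$ or $SO_2^\pm(q)$. Thus $C^\circ=T_r$, and $D$ divides $D_r$. ∎

**Lemma 5.3.** *An automorphism $\alpha$ of $S$ that fixes every irreducible character of maximal degree is inner-diagonal.*

*Proof.* Suppose $s\in S^*$ has centralizer $T_r$ in $H^*$, with $r$ toral. Then $\mathcal E(H,s)$ consists of a single character, of maximal degree $D_r$. Diagonal automorphisms preserve Lusztig series, while field and graph automorphisms permute them through the dual automorphisms [NTT, §2]. So the dual $\alpha^*$ of the field and graph part of $\alpha$ fixes the $H^*$-class of every such $s$.

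First let $S=P\Omega_8^+(q)$, so that $q$ is large. Only $O(q^3)$ elements of $T_r$ are fixed by a nontrivial automorphism of the root system, whereas $|T_r\cap S^*|\ge cq^4$. Any other $s\in T_r\cap S^*$ has centralizer $T_r$, and triality moves its class. The automorphisms satisfying the hypothesis form a normal subgroup of $\mathrm{Aut}(S)$. Its image in $C_f\times S_3$ does not contain $A_3$, so it lies in $C_f$.

Thus in every case $\alpha^*$ comes from a semilinear map of the natural module, possibly composed with inverse transpose for $L_n(q)$. Lift $x_r$ to a matrix of order $r$. Then $\alpha^*$ must preserve its eigenvalues.

*Type $L_n$.* Here $\alpha^*$ raises eigenvalues to the power $\pm p^i$, with $0\le i<f$. So $\pm p^i\in\langle q\rangle$ modulo $r_e$ for both $e=n$ and $e=n-1$. The plus sign gives $i=0$. The minus sign requires $ef$ to be even and $ef/2+i\equiv0\pmod f$ for both values of $e$, which is impossible.

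*Type $U_n$.* The power is $p^i$ with $0\le i<2f$. Modulo $r_{2n_0}$ we need $p^i\in\langle-q\rangle=\langle q^2\rangle$, so $i=0$.

*Other types.* The power is $p^i$ with $0\le i<f$. Use $e=2n$, or $e=2n-2$ for $P\Omega_{2n}^+$. We need $p^i\in\langle q\rangle$ modulo $r_e$, so $i=0$.

It remains to exclude the graph involution of $P\Omega_{2n}^\pm(q)$. In minus type take $s=x_{r_{2n}}$. In plus type take $s=(u,v)$, where $u$ and $v$ generate the cyclic tori of orders $q^{n-1}+1$ and $q+1$ in $SO^-_{2n-2}(q)$ and $SO_2^-(q)$. For $q$ odd both have nonsquare spinor norm, so $s\in\Omega^+_{2n}(q)$ in all cases.

In both types $s$ has $2n$ distinct eigenvalues, and no other scalar multiple of $s$ has the same eigenvalues. A similitude centralizing $s$ modulo scalars therefore lies in a maximal torus of the connected similitude group. So $s$ has centralizer $T_r$, and the graph involution moves its class. ∎

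## 6. A noncentral abelian chief factor forces a large degree

Let $T$ be simple of Lie type in characteristic $p$, arising from an algebraic group of rank $\lambda$. Let $s$ be its field parameter; for Suzuki and Ree groups, $s^2$ is the field size. Put $Q=|T|_p$ and $R=s^\lambda$. Write $\mathrm{cl}(X)$ for the number of conjugacy classes of $X$. The order formulas, the minimal degree bounds and [FG, Theorem 1.1] give
$$|T|\ge \frac{cQ^2R}{\lambda+1},\qquad d(T)\ge cR,\qquad \mathrm{cl}(T)\le CR.\tag{7}$$
Also $\lambda\le2\log_2R$ and $Q\le R^{2\lambda}$.

**Proposition 6.1.** *There is an absolute constant $\delta>0$ with the following property for all sufficiently large $R$. Let $V$ be a noncentral abelian minimal normal subgroup of a group $X$. Suppose $L=X/V$ is perfect and $L/Z(L)\cong T^k$ with $k\ge1$. Then*
$$b(X)\ge Q^kR^\delta.$$

*Proof.* For $1\ne g\in T$, let $a(g)$ be the least number of conjugates of $g$ that generate $T$. Put $a(1)=\infty$.

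**Step 1.** *There is an absolute constant $a_0$ such that $a(g)\le a_0$ outside at most $R^{1/2}$ classes.*

By [LS, Theorem 1.1], every element of $T$ is a product of at most $C\log|T|/\log|g^T|$ conjugates of $g\neq 1$. Since $T$ is $2$-generated, $a(g)$ satisfies a bound of the same form. If $\lambda$ is bounded, then $|g^T|\ge cR$ makes $a(g)$ bounded for all $g\ne1$.

So let $T$ be classical, with natural module of large dimension $m$. The support of $g$ is the least codimension of an eigenspace of a lift of $g$, over the algebraic closure. If the support is at least $m/20$, then $|g^T|\ge|T|^c$ by [LT, §6], and $a(g)$ is bounded.

Otherwise the module has a $g$-invariant decomposition $W\oplus W'$, with $\dim W\le m/10$ and $g$ scalar on $W'$. If there is a form, take $W'$ to be a maximal nondegenerate subspace of the large eigenspace and $W=(W')^\perp$.

There are at most $s+1$ choices for the scalar and $2m$ for the isometry type of $W$. There are at most $Cs^{\dim W}$ classes in the isometry group, or general linear group, of $W$ [FG]. A class of the full isometry or linear group gives at most $m$ classes of $T$. Since $R\ge s^{(m-1)/2}$, the number of classes of small support is at most $Cm^2s^{1+m/10}\le R^{1/2}$ for large $m$. This proves Step 1.

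With (7), it follows that
$$\sigma:=\sum_{\text{classes }g^T}R^{-1/(2a(g))}\le R^{1/2}+CR^{1-1/(2a_0)}.$$
Hence $|T|/\sigma\ge Q^2R^{2\delta}$ for a suitable absolute $\delta>0$ and all large $R$.

**Step 2.** *We may assume that every component of $L$ acts nontrivially on $V$.*

Write $L=L_1\cdots L_k$ as a central product of quasisimple groups. At least one acts nontrivially. Suppose $L_k$ acts trivially, and let $Y$ be the derived group of its preimage in $X$. Then $Y$ is quasisimple and normal, and $X$ induces only inner automorphisms on it.

So $Z(Y)\le Z(X)$, $V\cap Y=1$, and $X/Z(Y)\cong T\times X/Y$. Thus $b(X)\ge Q\,b(X/Y)$, and induction on $k$ applies to $X/Y$.

**Step 3.** *We have $|V|\ge R^{k/2}$.*

As an $L_1$-module over the prime field, $V\cong U^m$ with $U$ irreducible and nontrivial. A nontrivial orbit on $U$ has length greater than $d(T)$, so $|U|\ge R^{1/2}$.

Over the algebraic closure, an irreducible $L$-constituent of $V$ has the form $V_1\otimes\dots\otimes V_k$ with all $\dim V_i\ge2$. The scalar extension of $U$ is multiplicity-free, since the ground field is finite. Hence $m\ge2^{k-1}\ge k$, as required.

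**Step 4.** *Counting classes.*

Let $g\in L$ have image $(g_1,\dots,g_k)\in T^k$. If $g_i\ne1$, then $a(g_i)$ suitable $L_i$-conjugates of $g$ generate a subgroup of $L_i\langle g\rangle$ that projects onto the $i$th factor $T$. The derived group of this subgroup is $L_i$.

Since $C_V(L_i)=1$, we get $|V|\le|V:C_V(g)|^{a(g_i)}$. By Step 3,
$$|C_V(g)|/|V|\le R^{-k/(2a(g_i))}.$$
This also holds trivially when $g_i=1$. Taking the geometric mean over $i$ gives
$$|C_V(g)|/|V|\le\prod_{i=1}^kR^{-1/(2a(g_i))}.$$

At most $|V:[V,g]|=|C_V(g)|$ classes of $X$ lie over the class of $g$. At most $|Z(L)|$ classes of $L$ lie over each class of $T^k$. Therefore $\mathrm{cl}(X)\le|V||Z(L)|\sigma^k$, and
$$b(X)^2\ge\frac{|X|}{\mathrm{cl}(X)}\ge\left(\frac{|T|}{\sigma}\right)^k\ge Q^{2k}R^{2\delta}.\qquad∎$$

## 7. Proofs of Theorem B and Corollary C

**Step 1: $G'$ is perfect.** Otherwise choose a normal subgroup $M$ maximal such that $G/M$ is solvable and nonabelian. By [Is, Lemma 12.3], $G/M$ is a $t$-group for some prime $t$, or a Frobenius group.

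Suppose it is a $t$-group. If $t\ne p$, a character of degree $P$ is irreducible on $M$. If $t=p$, then $P\in\mathrm{cd}(G/M)$ by (F1), and a character of degree $D_r$ with $r$ toral is irreducible on $M$. In both cases Gallagher's theorem gives a degree that is a proper multiple of $P$, contradicting (F1).

So $G/M$ is Frobenius, with elementary abelian kernel $K/M$ of order $t^a$. Its complement has order $h\in\mathrm{cd}(G)$, where $h>1$ and $h\mid t^a-1$. By [Is, Theorem 12.4], each $\psi\in\mathrm{Irr}(K)$ satisfies $h\psi(1)\in\mathrm{cd}(G)$ or $t^a\mid\psi(1)^2$. Apply this to a constituent of a character of $G$ of degree $D$. For every $D\in\mathrm{cd}(S)$ we obtain
$$\mathrm{lcm}(h,D)\text{ divides a degree of }S,\quad\text{or}\quad t^a\mid D^2.\tag{8}$$

Suppose $t=p$. By Lemma 5.1, some $r\in\mathcal R$ divides $h$. Since $p^a>h\ge d(S)>q^2$, we have $p^a\nmid D_r^2$. Now (8) contradicts (5).

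Suppose $t\ne p$. Taking $D=P$ in (8) and using (F1) gives $h=P$. For any degree $D\ne1,P$, (8) and (F1) then give $P<t^a\le(D_{p'})^2$. But $S$ has the unipotent degree
$$\frac{q(q^{n-1}-\epsilon^{n-1})}{q-\epsilon},\qquad\frac{(q^n-1)(q^n-q)}{2(q+1)},\qquad\frac{q^{2n}-q^2}{q^2-1}$$
in the linear or unitary case, in types $B_n$ and $C_n$, and in types $D_n$ and ${}^2D_n$, respectively. Its $p'$-part is less than $2q^{n-2}$, $q^{2n-2}$ and $2q^{2n-4}$, respectively. In each case this is less than $\sqrt P$ for large $S$, a contradiction.

**Step 2: the top chief factor of $G'$.** Choose a chief factor $G'/M$ of $G$. By Step 1, $G'/M\cong T^k$ with $T$ nonabelian simple.

Suppose $T$ is sporadic or $T=A_m$ with $m\ge7$. Then $T$ has a nontrivial extendible character $\tau$ with $b(T)\ge2^{c\tau(1)}$. For $A_m$, take $\tau(1)=m-1$ and use $b(A_m)\ge2^{m-1}$ for $m\ge10$ [TV, Lemma 2.4]. By (F3),
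$$q^{3\ell^2}>b(S)\ge b(T)^k\ge2^{ck\tau(1)}\ge2^{c\,d(S)}.$$
This contradicts (F5) for large $S$.

So $T$ is of Lie type, in characteristic $p$ by Lemma 3.2. In the notation of Section 6, (F1) and (F3) give $Q^k=P$ and $kQ\ge d(S)$. Since $k\le\ell^2\log_2q$, it follows that $Q\ge q^{\ell/2}$. As $\log_2Q\le4(\log_2R)^2$, we get
$$\log_2R\ge\sqrt{(\ell\log_2q)/8}.$$
Thus $R$ is large and $R^\delta>\beta$.

**Step 3: $M$ is central in $G'$.** Put $M_0=[M,G']$. Since $G'$ is perfect, the three subgroups lemma gives $[M_0,G']=M_0$. Suppose $M_0\ne1$, and let $M_0/M_1$ be a chief factor of $G'$. It is not central.

If it is abelian, Proposition 6.1 applied to $G'/M_1$ gives $b(G)\ge PR^\delta>\beta P$. This contradicts (3).

If it is nonabelian, then $G$ has a nonabelian chief factor $M_0/M_2$. By (F2) and (F3), some nonlinear character of $G$ is irreducible on $M_0$. Also $G/M$ has an irreducible character of degree $P$. Their product is irreducible by Gallagher's theorem, contradicting (F1).

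Hence $M=Z(G')$. By Proposition 3.3, $L=G'$ is quasisimple with $L/Z(L)\cong S$.

**Step 4: the structure of $G$.** Let $Y=C_G(L)$. Then $S\le G/Y\le\mathrm{Aut}(S)$ and $\mathrm{cd}(G/Y)\subseteq\mathrm{cd}(S)$. By Clifford's theorem, every character of $S$ of maximal degree is $G$-invariant. Lemma 5.3 gives $G/Y\le\mathrm{Inndiag}(S)$.

It remains to show that $Y=Z(G)$. Fix a toral $r\in\mathcal R$. Since $H^*=S^*T_r$ and $r\nmid z$, every coset of $S^*$ contains an element of $T_r$ of order divisible by $r$. Such an element has centralizer $T_r$. So over each character of $Z(L)$ there is an irreducible character of $L$ of degree $D_r$.

Given $\gamma\in\mathrm{Irr}(Y)$, choose such a character $\theta$ lying over the same character of $Z(L)=L\cap Y$ as $\gamma$. Then $\theta\gamma$ is an irreducible character of the normal subgroup $LY$, of degree $D_r\gamma(1)$. Since $D_r$ is maximal, $\gamma$ must be linear and $G$-invariant. This holds for all $\gamma$, so $Y=Z(G)$. Theorem B follows. ∎

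*Proof of Corollary C.* Except for the symplectic groups in odd characteristic, the listed groups have $z=1$. Then $G'\cong S$ and $\mathrm{Inndiag}(S)=S$, so Theorem B gives $G\cong S\times Z(G)$.

Let $S=PSp_{2n}(q)$ with $q$ odd. By (F5), a character of $G$ of degree $d(S)$ restricts to an irreducible Weil character of $G'$. That Weil character is $G$-invariant, so $G$ induces no outer diagonal automorphism. Hence $G=G'Z(G)$ and $\mathrm{cd}(G')=\mathrm{cd}(S)$.

The group $Sp_{2n}(q)$ has both degrees $(q^n\pm1)/2$, whereas $S$ has only one. So $G'\cong S$, and $G\cong S\times Z(G)$. ∎

## References

[At] J. H. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.

[BNOT] C. Bessenrodt, H. N. Nguyen, J. B. Olsson, H. P. Tong-Viet, Complex group algebras of the double covers of the symmetric and alternating groups, *Algebra Number Theory* 9 (2015).

[BTZ] C. Bessenrodt, H. P. Tong-Viet, J. Zhang, Huppert's conjecture for alternating groups, *J. Algebra* 470 (2017).

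[BY] F. Bian, Y. Yang, Almost simple groups with identical character degree multisets, arXiv:2612.04755.

[Ca] R. W. Carter, *Finite Groups of Lie Type*, Wiley, 1985.

[FG] J. Fulman, R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, *Trans. Amer. Math. Soc.* 364 (2012).

[GM] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.

[GT] R. Guralnick, P. H. Tiep, The non-coprime $k(GV)$ problem, *J. Algebra* 293 (2005).

[Hu] B. Huppert, Some simple groups which are determined by the set of their character degrees I, *Illinois J. Math.* 44 (2000).

[Is] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[KLST] W. Kimmerle, R. Lyons, R. Sandling, D. Teague, Composition factors from the group ring and Artin's theorem on orders of simple groups, *Proc. London Math. Soc.* 60 (1990).

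[LMT] M. Larsen, G. Malle, P. H. Tiep, The largest irreducible representations of simple groups, arXiv:1010.5628.

[LS] M. W. Liebeck, A. Shalev, Diameters of finite simple groups: sharp bounds and applications, *Ann. of Math.* 154 (2001).

[LT] M. Larsen, P. H. Tiep, Uniform character bounds for finite classical groups, arXiv:2403.09046.

[Lü] F. Lübeck, Smallest degrees of representations of exceptional groups of Lie type, *Comm. Algebra* 29 (2001).

[Ma1] G. Malle, Height 0 characters of finite groups of Lie type, *Represent. Theory* 11 (2007).

[Ma2] G. Malle, Extensions of unipotent characters and the inductive McKay condition, *J. Algebra* 320 (2008).

[MZ] G. Malle, A. E. Zalesskii, Prime power degree representations of quasi-simple groups, *Arch. Math.* 77 (2001).

[NTT] G. Navarro, P. H. Tiep, A. Turull, Brauer characters with cyclotomic field of values, *J. Pure Appl. Algebra* 212 (2008).

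[Ol] J. B. Olsson, Remarks on symbols, hooks and degrees of unipotent characters, *J. Combin. Theory Ser. A* 42 (1986).

[Se] G. M. Seitz, Cross-characteristic embeddings of finite groups of Lie type, *Proc. London Math. Soc.* 60 (1990).

[Si] C. L. Siegel, Approximation algebraischer Zahlen, *Math. Z.* 10 (1921).

[TV] H. P. Tong-Viet, Simple classical groups of Lie type are determined by their character degrees, *J. Algebra* 357 (2012); arXiv:1105.4260.

[TV2] H. P. Tong-Viet, Huppert's Conjecture for finite simple exceptional groups of Lie type, arXiv:2405.07422.

[TZ] P. H. Tiep, A. E. Zalesskii, Minimal characters of the finite classical groups, *Comm. Algebra* 24 (1996).

[Va] A. V. Vasil'ev, Arithmetic invariants for finite simple and related groups, arXiv:2608.12783.

[WZ] S. Wang, Z. Zheng, A counterexample to Huppert's conjecture, Hexagon preprint 2610.00529v1 (2026), as described in [BY, §3].
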